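\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand\C{\mathbb{C}}
\newcommand\CDach{\widehat{\C}}
\newcommand\R{\mathbb{R}}
\newcommand\D{\mathbb{D}}
\newcommand\B{\mathbb{B}}
\newcommand\Hy{\mathbb{H}}
\newcommand\Sp{\mathbb{S}}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\setenumerate[1]{label=\upshape(\roman*),itemsep=3pt,topsep=3pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

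\title{Which Rational Maps Have Uniformly Quasi-regular Extensions?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a rational map $f\colon\CDach\to\CDach$ of degree at least two extends to a uniformly quasi-regular self-map of the ball bounded by $\CDach$ if and only if it has no recurrent critical point and at most one periodic Fatou component. This completes a classification begun by Martin.

In particular, a rational map whose Julia set is the whole sphere extends precisely when it is semi-hyperbolic. Thus every expanding rational Thurston map extends to a uniformly quasi-regular map of $\Sp^3$. For these maps Meyer and M\"unch had constructed an extension to a neighborhood of $\CDach$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we determine the rational maps that can be extended to three dimensions so that the iterates of the extension have uniformly bounded distortion.

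A M\"obius transformation of the Riemann sphere $\CDach$ extends conformally to the ball. By Liouville's theorem no other rational map does. One therefore looks for a \emph{quasi-regular} extension, which may distort infinitesimal balls by a bounded amount. For quasi-conformal homeomorphisms such extensions always exist, by work of Beurling and Ahlfors \cite{BA56} and Ahlfors \cite{Ahl64} in low dimensions and of Tukia and V\"ais\"al\"a \cite{TV82} in general. In dynamics one asks for more. A map is \emph{uniformly quasi-regular} if a single bound on the distortion holds for all its iterates. Non-injective examples in dimension three were first found by Iwaniec and Martin \cite{IM96}.

Mayer \cite{May97} extended Latt\`es maps to uniformly quasi-regular maps of $\Sp^3$. Martin \cite{Mar04} took up the problem of deciding which rational maps extend in this way to hyperbolic $3$-space. He constructed extensions for maps with an inverse disk system, a class of maps with a single attracting basin and a Cantor Julia set. He also found obstructions: there is no extension if the map has a super-attracting cycle, a Siegel disk or a Herman ring, or two attracting or parabolic cycles. Maps with Julia set $\CDach$ were not classified, and Fletcher and Macclure \cite[Section~1.3]{FMac20} list this case as an open question.

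Meyer and M\"unch \cite{MM25} treated \emph{expanding rational Thurston maps}, that is, postcritically finite rational maps with Julia set $\CDach$. They extended such a map to a neighborhood of the sphere, so that the iterates have uniformly bounded distortion wherever they are defined. The domains of these iterates shrink to $\CDach$. In a related direction, Fletcher and Martin \cite{FM26} recently showed that a line segment is the Julia set of a uniformly quasi-regular map of $\Sp^3$, while a quasi-circle is not.

We now state our result. Let $\Hy$ be the upper half-space, or equivalently the unit ball, with boundary $\CDach$. An \emph{extension} of a rational map $f$ is a continuous map $F\colon\Hy\cup\CDach\to\Hy\cup\CDach$ with $F(\Hy)\subset\Hy$ and $F|_{\CDach}=f$. We call it (uniformly) quasi-regular if it is so in $\Hy$. By reflection it then becomes a (uniformly) quasi-regular map of $\Sp^3$. A point is \emph{recurrent} if it is the limit of a subsequence of its own orbit. Periodic points count as recurrent.

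\begin{theorem}\label{thm:main}
A rational map $f$ of degree at least two has a uniformly quasi-regular extension if and only if
\begin{enumerate}[label=\upshape(\alph*)]
\item\label{a} no critical point of $f$ is recurrent, and
\item\label{b} at most one component of the Fatou set of $f$ is periodic.
\end{enumerate}
\end{theorem}

A rational map is \emph{semi-hyperbolic} if it has no parabolic cycle and no recurrent critical point in its Julia set.

\begin{corollary}\label{cor:main}
A rational map $f$ with Julia set $\CDach$ has a uniformly quasi-regular extension if and only if it is semi-hyperbolic. In this case there is a uniformly quasi-regular map $F\colon\Sp^3\to\Sp^3$ with $F|_{\CDach}=f$ such that each component of $\Sp^3\setminus\CDach$ is the basin of an attracting fixed point. This applies to every expanding rational Thurston map.
\end{corollary}

Restricting $F$ to a thin shell around $\CDach$ gives the theorem of Meyer and M\"unch. Semi-hyperbolicity is a real restriction. The maps with Julia set $\CDach$ form a set of positive measure \cite{Ree86}, and almost none of them is semi-hyperbolic \cite{Asp16}. Theorem~\ref{thm:main} also decides the parabolic cases. For instance, $z+1/z$ has two petals at $\infty$ and does not extend (compare \cite[Remark~1.6]{FMac20}), whereas $z+2+1/z$ does.

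Several ideas in the proof come from earlier work. As in \cite{MM25}, we scale the distance to the sphere by the derivative of $f$, and we use a winding map near critical points. Orbits far from the sphere are sent into a trap, in the spirit of \cite{IM96}. The theorem of Ma\~n\'e \cite{Man93}, together with distortion estimates of the kind used in \cite{CJY94}, takes the place of postcritical finiteness. The necessity of \ref{a} was suggested by Rivera-Letelier's characterization of semi-hyperbolicity through a doubling property \cite{Riv10}. Our proof of it uses Przytycki's method of shrinking neighborhoods \cite{Prz98}. Along the way we reprove Martin's obstructions.

\subsection{Organization of the paper}
Section~\ref{sec:notation} fixes notation. Section~\ref{sec:background} collects known results and compares a quasi-regular extension with its boundary values. In Section~\ref{sec:first} we construct a quasi-regular extension $G$ that has a simple form near the sphere. In Section~\ref{sec:uqr} we modify $G$ on a compact set and show that the result is uniformly quasi-regular. Section~\ref{sec:necessity} shows that \ref{a} and \ref{b} are necessary.

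\section{Notation}\label{sec:notation}

Points of $\R^3$ are written $x=(z,h)$ with $z\in\C$, and $h=h(x)$ is the \emph{height} of $x$. Thus $\Hy=\{h>0\}$. The hyperbolic metric on $\Hy$ is $\rho$, and $o=(0,1)$. We have
\begin{equation}\label{eq:cosh}
\cosh\rho(x,o)=\frac{1+|x|^2}{2h(x)},\qquad\text{and hence}\qquad |x|\le e^{\rho(x,o)}.
\end{equation}
We identify $\Hy$ with the unit ball $\B$ by the M\"obius transformation that sends $o$ to the center and restricts to stereographic projection. M\"obius transformations of $\CDach$ act on $\Hy$ as isometries, and rotations fix $o$. The phrase ``at bounded distance'' always refers to $\rho$.

Euclidean balls and disks are denoted by $B(x,r)\subset\R^3$ and $D(z,r)\subset\C$, and $\D=D(0,1)$. A subscript $\sigma$, as in $D_\sigma$ or $\diam_\sigma$, indicates the spherical metric. The Julia set of $f$ is $J(f)$ and its set of critical points is $\crit(f)$.

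The letter $C$ stands for a positive constant that may change from line to line. We write $a\lesssim b$ if $a\le Cb$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Constants never depend on the iterate under consideration.

\section{Background}\label{sec:background}

\subsection{Rational maps}
We use Sullivan's theorem, the classification of periodic Fatou components and the local theory of fixed points; see \cite{Mil06}. Koebe's theorems will also be applied in the spherical metric, to maps whose domain and image have spherical diameter at most $1$. After rotations such sets lie in $\D$, where the two metrics are comparable.

The following is a special case of the results of \cite{Man93}; see also \cite{ST00}.

\begin{theorem}[Ma\~n\'e]\label{thm:mane}
Let $f$ be a rational map of degree at least two without recurrent critical points. Then $f$ has no Siegel disk and no Herman ring. If $w\in J(f)$ is not a parabolic periodic point and $\epsilon>0$, then there are a neighborhood $U$ of $w$ and a number $N$ with the following property. For all $n\ge0$, each component $W$ of $f^{-n}(U)$ satisfies $\diam_\sigma W\le\epsilon$, and $f^n\colon W\to U$ has degree at most $N$.
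\end{theorem}

Suppose that $f$ satisfies \ref{a} and \ref{b}. If there is a periodic Fatou component, it is fixed. It is then the immediate basin of an attracting fixed point with non-zero multiplier, or of a parabolic fixed point with a single petal. So after a M\"obius conjugation $f$ is of one of three types:
\begin{description}
\item[Type I] $J(f)=\CDach$;
\item[Type II] $f(z)=\lambda z+b+O(1/z)$ near $\infty$, with $|\lambda|>1$;
\item[Type III] $f(z)=\lambda z+b+O(1/z)$ near $\infty$, with $\lambda=b=1$.
\end{description}
For types II and III every orbit in the Fatou set converges to $\infty$.

\subsection{Quasi-regular maps}
A non-constant continuous map $G\in W^{1,3}_{\mathrm{loc}}$ is \emph{$K$-quasi-regular} if $\|DG\|^3\le K\det DG$ almost everywhere. We call $K_G(x)=\|DG(x)\|^3/\det DG(x)$ the \emph{distortion} of $G$ at $x$.

The following facts can be found in \cite{Ric93}. Quasi-regular maps are discrete and open, and their branch sets have topological dimension at most $1$. Compositions are quasi-regular and obey the chain rule, so $K_{G_1\circ G_2}(x)\le K_{G_1}(G_2(x))K_{G_2}(x)$ almost everywhere. A locally bounded family of $K$-quasi-regular maps is normal, and its limits are $K$-quasi-regular or constant.

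A $K$-quasi-regular extension is a proper self-map of $\B$. It therefore has bounded multiplicity and lies in $W^{1,3}(\B)$. Consequently reflection turns it into a $K$-quasi-regular map of $\Sp^3$, which we denote by the same letter.

\begin{theorem}\label{thm:qr}
Let $G$ be $K$-quasi-regular.
\begin{enumerate}
\item\label{schwarz} If $G\colon\Hy\to\Hy$, then $\rho(G(x),G(y))\le\beta(\rho(x,y)+2)$, where $\beta=\beta(K)\ge1$.
\item\label{sup} If $G\colon B(x,r)\to\R^3$ and $s>0$, then $|G(x)|^s\le C(K,s)\,r^{-3}\int_{B(x,r)}|G|^s$.
\item\label{qs} If $G\colon B(x,2r)\to\R^3$ is injective, then $G$ is quasi-symmetric on $B(x,r)$, with a distortion function that depends only on $K$.
\end{enumerate}
\end{theorem}

Part \ref{schwarz} is \cite[Theorem~11.2]{Vuo88}, and we call it the \emph{Schwarz lemma}. Part \ref{sup} is \cite[Theorem~3.34]{HKM93}, applied to the coordinate functions of $G$, which are $\mathcal A$-harmonic \cite[Chapter~14]{HKM93}. For \ref{qs} see \cite[Theorem~11.14]{Hei01}.

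We also need the Denjoy--Wolff theorem of Fletcher and Macclure \cite[Theorem~1.8]{FMac20}; see \cite{Fle26} for a recent generalization.

\begin{theorem}\label{thm:DW}
The iterates of a proper, surjective, non-injective, uniformly quasi-regular map $\Hy\to\Hy$ converge locally uniformly to a point $p\in\Hy\cup\CDach$.
\end{theorem}

This applies to a uniformly quasi-regular extension of a rational map of degree at least two. By continuity $p$ is then a fixed point.

\subsection{An extension and its boundary values}
Where a rational map has no poles, it determines its quasi-regular extensions up to bounded distance.

\begin{lemma}\label{lem:compare}
Let $G$ be a $K$-quasi-regular extension of a rational map $g$ that has no pole in $D(z,r)$. Put $\Delta=\diam g(D(z,r/2))$. Then, with $C=C(K)$,
\begin{enumerate}
\item\label{c1} $\rho\big(G(z,r),(g(z),\Delta)\big)\le C$;
\item\label{c2} $\diam g(D(z,(1-\epsilon)r))\le C\epsilon^{-\beta}\Delta$ for $0<\epsilon<1$;
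\item\label{c3} $\Delta\le C\diam g(D(z,r/4))$.
\end{enumerate}
\end{lemma}

\begin{proof}
After composing with similarities we may assume that $z=0$, $r=1$ and $G(o)=o$. The reflected map has no pole in $B(0,1)$. By \eqref{eq:cosh} and the Schwarz lemma, $|G(x)|\le C|h(x)|^{-\beta}$ in this ball. Apply Theorem~\ref{thm:qr}\,\ref{sup} to $B(x,\epsilon)$ with $s=1/(2\beta)$. The mean of $|h|^{-1/2}$ over such a ball is at most $C\epsilon^{-1/2}$, so
\begin{equation}\label{eq:growth}
|G(x)|\le C\epsilon^{-\beta}\qquad\text{for }|x|\le1-\epsilon.
\end{equation}

Hence, for fixed $K$, the maps normalized in this way form a normal family in $B(0,1)$. A limit maps $\D$ into $\C$. By the Schwarz lemma it maps $(0,1/2)$ into $\Hy$. So it is non-constant, therefore discrete, and in particular non-constant on $D(0,1/2)$. This shows $\Delta\ge1/C$.

Now \ref{c1} and \ref{c2} follow from \eqref{eq:growth}. For \ref{c3}, apply \ref{c1} with the radii $r$ and $r/2$ and use the Schwarz lemma.
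\end{proof}

Rotating the target so that $g(z)=0$ gives a spherical version.

\begin{corollary}\label{cor:spherical}
Let $G$ be a $K$-quasi-regular extension of $g$, and suppose $\diam_\sigma g(D(z,r))\le1$. Put $\Delta=\diam_\sigma g(D(z,r/2))$. Then Lemma~\ref{lem:compare}\,\ref{c2} and \ref{c3} hold for spherical diameters. Moreover
\[
\big|\rho(G(z,r),o)-\log(1/\Delta)\big|\le C(K),
\]
and in $\overline\B$ the Euclidean distance from $G(z,r)$ to $g(z)$ is at most $C(K)\Delta$.
\end{corollary}

\begin{corollary}\label{cor:cone}
Let $G$ be a $K$-quasi-regular extension of $g$, where $g(z)\sim az^k$ as $z\to0$, with $a\ne0$ and $k\in\mathbb Z\setminus\{0\}$. Let $M>0$. For small $h$ and $|z|\le Mh$, the point $G(z,h)$ is at bounded distance from $(0,h^k)$, with a bound depending on $G$ and $M$. Moreover $|k|\le\beta$.
\end{corollary}

\begin{proof}
The point $(z,h)$ is at bounded distance from $(2h,h)$. Apply Lemma~\ref{lem:compare}\,\ref{c1} to $D(2h,h)$, for which $|g(2h)|\asymp\Delta\asymp h^k$, and then the Schwarz lemma. For the last claim, apply the Schwarz lemma to $(0,h)$ and $(0,h^2)$ and let $h\to0$.
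\end{proof}

\section{A first extension}\label{sec:first}

In this section and the next, $f$ satisfies \ref{a} and \ref{b} and is normalized to be of type I, II or III.

\subsection{Outline}
Away from the critical points we extend $f$ by multiplying heights by the derivative. This operation commutes with composition, so Koebe's theorem controls the distortion of its iterates. In a cone over each critical point we use a winding map instead. This leads to a quasi-regular extension $G$.

In Section~\ref{sec:uqr} we will see that an orbit staying close to the sphere meets these cones only a bounded number of times. We then compose $G$ with a map that pushes points away from the sphere, so that every other orbit falls into a region where the distortion is summable.

\subsection{Coordinates and lifts}
For type I, let $X=\CDach$ with the spherical metric, and let $(z,h)\in X\times[0,\infty)$ stand for the point $e^{-h}z\in\overline\B$. We call these \emph{spherical coordinates}. For types II and III, let $X=\C$ with the Euclidean metric, and keep the half-space coordinates. In both cases the product metric on $X\times[0,\infty)$ is conformal to the Euclidean metric.

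Until the end of Section~\ref{sec:uqr}, heights refer to these coordinates, and distances, disks and diameters in $X$ refer to the metric just chosen. We say that $(z,h')$ lies \emph{above} $(z,h)$ if $h'\ge h$.

\begin{definition}
Let $g$ be a holomorphic map between domains with conformal metrics, and let $g^\#$ be the norm of its derivative in these metrics. The \emph{lift} of $g$ is
\[
\widehat g(z,h)=\big(g(z),\,h\,g^\#(z)\big).
\]
\end{definition}

By the chain rule, the lift of a composition is the composition of the lifts. Where $g^\#\ne0$, we have in orthonormal frames
\begin{equation}\label{eq:Dlift}
D\widehat g=g^\#\begin{pmatrix}O&0\\ h\nabla\log g^\#&1\end{pmatrix},
\end{equation}
with a rotation $O$. So the distortion of $\widehat g$ is bounded in terms of $h|\nabla\log g^\#|$.

\subsection{The winding map}
For $k\ge2$ define, on $\C\times[0,\infty)$,
\[
P_k(w,t)=\max(|w|,t)^{k-1}\left(\frac{w^k}{|w|^{k-1}},\,kt\right).
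\]
This is the winding map $(w,t)\mapsto(w^k/|w|^{k-1},kt)$ followed by a radial stretch, so it is quasi-regular. For $t\le|w|$ it is the Euclidean lift of $w\mapsto w^k$.

\begin{lemma}\label{lem:G0}
Use spherical coordinates and spherical lifts, whatever the type of $f$. There are a quasi-regular extension $G_0$ of $f$ and $\kappa_0>0$ such that $G_0=\widehat f$ on $\{h\le\kappa_0\dist_\sigma(z,\crit(f))\}$, and $G_0$ is a translation of $\R^3$ near the center of $\B$.
\end{lemma}

\begin{proof}
For each critical point $c$, of local degree $k$, choose conformal coordinates $\phi$ at $c$ and $\psi$ at $f(c)$ with $\psi\circ f\circ\phi^{-1}(w)=w^k$. Choose $r_0>0$ so small that the sets $U_c=\{|\phi|\le r_0\}$ are disjoint closed disks. Let $\tau>0$ be a smooth function on $\CDach$ that equals $r_0/(2\phi^\#)$ on each $U_c$.

On the collar $\{h\le\tau(z)\}$ define
\[
G_0=\widehat{\psi^{-1}}\circ P_k\circ\widehat\phi\quad\text{over }U_c,\qquad G_0=\widehat f\quad\text{elsewhere}.
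\]
The two formulas agree where $h\phi^\#(z)\le|\phi(z)|$, in particular near $\partial U_c$. So $G_0$ is Lipschitz on the collar, and by \eqref{eq:Dlift} it has bounded distortion. It equals $\widehat f$ on the required set if $\kappa_0$ is small. We take $\kappa_0<1/10$, so that this set misses $B(0,1/2)$.

Write $G_0(z,\tau(z))=(g(z),\ell(z))$. Then $\ell$ is positive and Lipschitz. The map $g$ equals $f$ outside the sets $\{|\phi|\le r_0/2\}$. On these sets it is a constant multiple of $w^k/|w|^{k-1}$ in the coordinates above. Thus $g$ is Lipschitz, and its Jacobian has a positive lower bound. Put
\[
G_0(z,h)=\big(g(z),\,\ell(z)+h-\tau(z)\big)\qquad\text{for }h\ge\tau(z),
\]
and let $G_0$ fix the center. In the product metric this map is Lipschitz with Jacobian bounded below. Hence $G_0$ is a quasi-regular extension of $f$.

Finally, pick $a\in B(0,1/2)$ near which $G_0$ is a diffeomorphism. By the disk theorem \cite[Chapter~8]{Hir76}, there is a diffeomorphism supported in $B(0,1/2)$ that agrees near $0$ with the local inverse $x\mapsto G_0^{-1}(G_0(a)+x)$. Precomposing $G_0$ with it gives the last property.
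\end{proof}

\subsection{The map $G$}
Let $S\subset X$ be the set of critical points of $f$, together with its poles in $\C$ if $f$ is of type II or III.

\begin{proposition}\label{prop:G}
There are a quasi-regular extension $G$ of $f$ and $\kappa\in(0,1/2)$ with the following properties.
\begin{enumerate}
\item\label{G1} $G=\widehat f$ on $\mathcal R=\{(z,h):h<\kappa\dist(z,S)\}$.
\item\label{G2} For type I, $G$ is a translation near the center of $\B$.
\item\label{G3} For types II and III, put $A(z,h)=(\lambda z+b,|\lambda|h)$. For large $|x|$,
\[
|G(x)-A(x)|\lesssim\frac1{|x|},\qquad \|DG(x)-DA\|\lesssim\frac1{|x|^2},\qquad \big|h(G(x))-|\lambda|h(x)\big|\lesssim\frac{h(x)}{|x|^2}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For type I take $G=G_0$. Let $f$ be of type II or III. Fix a smooth function $\chi\colon[0,\infty]\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty]$. Write $\langle z\rangle=(1+|z|^2)^{1/2}$.

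\smallskip
\emph{Step 1: passing to Euclidean lifts.} Let $\Lambda(z,h)$ be the point of the half-space whose spherical coordinates are $(z,2h/\langle z\rangle^2)$. Wherever $G_0$ is the spherical lift of $f$, we have $G_0\circ\Lambda=\Lambda\circ\widehat f$, with $\widehat f$ the Euclidean lift. The point $\Lambda(z,h)$ is the image of $(0,s)$, where $s=\tanh(h/\langle z\rangle^2)$, under the rotation $w\mapsto(w+z)/(1-\bar zw)$. Therefore
\[
\Lambda(z,h)=\frac{\big((1-s^2)z,\ s\langle z\rangle^2\big)}{1+s^2|z|^2}.
\]
For $h\le\langle z\rangle$ this gives $|\Lambda(x)-x|\lesssim h^2/\langle z\rangle$ and $\|D\Lambda(x)-\id\|\lesssim h/\langle z\rangle$. For small $\epsilon>0$ put
\[
\Xi=\id+\chi\Big(\frac h{\epsilon\langle z\rangle}\Big)(\Lambda-\id).
\]
Then $\|D\Xi-\id\|\le C\epsilon$, and $\Xi$ is the identity on $\C$. So $\Xi$ is a bi-Lipschitz homeomorphism of the closed half-space, and $|\Xi(x)-x|\le C\epsilon|x|$. Let $G_1=\Xi^{-1}\circ G_0\circ\Xi$. This is a quasi-regular extension of $f$.

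The local forms of $f$ at $S$ and at $\infty$ show that
\[
\dist(z,S)\lesssim\langle z\rangle,\qquad |f'(z)|\dist(z,S)\lesssim\langle f(z)\rangle,\qquad \frac{\dist(z,S)}{\langle z\rangle^2}\lesssim\dist_\sigma(z,\crit(f)).
\]
Let $\kappa$ be small, depending on $\epsilon$, and let $x\in\mathcal R$. Then $\Xi=\Lambda$ at both $x$ and $\widehat f(x)$, and $G_0$ is the spherical lift at $\Lambda(x)$. Hence $G_1=\widehat f$ on $\mathcal R$.

\smallskip
\emph{Step 2: correcting near $\infty$.} In the ball model $G_0$ is smooth near the boundary point $\infty$, and by \eqref{eq:Dlift} its derivative there is conformal. In half-space coordinates this gives $|G_0(x)-A(x)|=o(|x|)$ and $DG_0(x)\to DA$ as $x\to\infty$. So for large $|x|$,
\begin{equation}\label{eq:G1A}
|G_1(x)-A(x)|\le C\epsilon|x|,\qquad\|DG_1(x)-DA\|\le C\epsilon,
\end{equation}
with $C$ independent of $\epsilon$. For large $|x|$ define
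\[
G_2=A+\chi(h/|z|)(\widehat f-A).
\]
We have $f(z)-\lambda z-b=O(1/z)$, $f'-\lambda=O(z^{-2})$ and $f''=O(z^{-3})$. Thus $G_2$ satisfies the estimates in \ref{G3}. Also $G_2=\widehat f$ at all points of $\mathcal R$ with $|x|$ large, since $h\le|z|$ there.

For large $R_0$, let $G=G_1$ on $\{|x|\le R_0\}$, and let $G=G_2+\chi(|x|/R_0)(G_1-G_2)$ elsewhere. By \eqref{eq:G1A}, $\|DG-DA\|\le C\epsilon+C/R_0$ for $|x|\ge R_0$. So $G$ is quasi-regular if we first choose $\epsilon$ small and then $R_0$ large. Convex combinations preserve the boundary values, the positivity of the height, and \ref{G1}.
\end{proof}

\section{Definition and uniform quasi-regularity of the extending map}\label{sec:uqr}

The extension will be $F=H\circ G$, where $H$ moves each point to a point above it. We first estimate orbits without specifying $H$. A sequence of points $x_j=(z_j,h_j)$, $0\le j\le n$, in $\Hy$ is called \emph{rising} if $x_{j+1}$ lies above $G(x_j)$ for all $j<n$.

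\subsection{Orbits near infinity}
Let $f$ be of type II or III. Given $R$, an \emph{excursion} is a rising sequence with $|x_j|\ge R$ for all $j<n$.

\begin{lemma}\label{lem:excursion}
If $R$ is large, every excursion satisfies $\sum_{j<n}|x_j|^{-2}\lesssim1/R$ and $h_n\ge h_0/2$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:G}\,\ref{G3}, we have $|x_{j+1}|\ge\frac12(1+|\lambda|)|x_j|$ for type II, and $\Re z_{j+1}\ge\Re z_j+\frac12$ for type III. Either inequality gives the first claim. The second follows from the first, because $h_{j+1}\ge h_j(1-C|x_j|^{-2})$.
\end{proof}

Fix such an $R$, large enough that also $S\subset D(0,R-2)$, and put $Y=\{z\in\C:|z|\le R\}$. For type I put $Y=\CDach$.

\subsection{Pull-backs of small disks}

\begin{lemma}\label{lem:pullback}
There are $r_*\in(0,1/2)$ and $C_0\ge1$ with the following properties. Suppose $f^n(z)=w\in Y$, and let $W(r)$ be the component of $f^{-n}(D(w,r))$ that contains $z$.
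\begin{enumerate}
\item\label{p1} For $r\le r_*$ the set $W(r)$ is a simply connected domain in $X$. For type I its diameter is at most $1$.
\item\label{p2} For $r\le r_*/2$ we have $(f^n)^\#(z)\diam W(r)\le C_0r$.
\item\label{p3} For each $M$ there is $M'$, depending only on $M$ and $f$, such that $D(z,M\diam W(r))\subset W(M'r)$ whenever $M'r\le r_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove \ref{p1} together with a uniform bound $N$ for the degree of $f^n$ on $W(r)$. Since $Y$ is compact, it suffices to do so for disks in a small neighborhood of a given point $w_0\in Y$. Note that the preimage components of a simply connected hyperbolic domain containing at most one critical value are simply connected, and each contains at most one critical point.

If $w_0\in J(f)$, apply Theorem~\ref{thm:mane} with $\epsilon\le1$ smaller than the distance between any two critical values of $f$. This bounds the degree, and \ref{p1} follows by induction on $n$. If $w_0$ is in the Fatou set, then $f$ is of type II or III, and critical orbits in the Fatou set accumulate only at $\infty$. So a small neighborhood of $w_0$ contains at most one critical value of $f^n$, for every $n$. Hence $W(r)$ is simply connected, and its degree is a local degree of $f^n$. As no critical point is periodic, this is at most $\prod_c\deg(f,c)$. For types II and III we have $W(r)\subset\C$, since $\infty$ is fixed.

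For the remaining claims we may work in the Euclidean metric, after rotations if $f$ is of type I. Let $s\le r_*$, and let $\Phi\colon\D\to W(s)$ be conformal with $\Phi(0)=z$. Then $u=(f^n\circ\Phi-w)/s$ is a Blaschke product of degree at most $N$ with $u(0)=0$. For $t<1$, the set $\{|u|<t\}$ lies in the union of the pseudo-hyperbolic disks of radius $t^{1/N}$ about the zeros of $u$. Its component containing $0$ therefore lies in $D(0,\theta)$, where $\theta=\theta(t,N)<1$ and $\theta\to0$ as $t\to0$. Koebe's theorems and $|u'(0)|\le1$ give
\[
\diam W(ts)\le\frac{2\theta\,|\Phi'(0)|}{(1-\theta)^2},\qquad D\big(z,\tfrac14|\Phi'(0)|\big)\subset W(s),\qquad |\Phi'(0)|\,|(f^n)'(z)|\le s.
\]
For \ref{p2} take $s=2r$ and $t=1/2$. For \ref{p3} take $s=M'r$ and $t=1/M'$, with $M'$ large.
\end{proof}

\subsection{Orbits near the sphere}
Let $0<\delta<\min(r_*,\kappa)/2$. This number will be fixed in Proposition~\ref{prop:chains}.

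\begin{definition}
A point $(z,h)$ is \emph{regular} if it lies in $\mathcal R$. It is \emph{singular} if $\kappa|z-c|\le h\le\delta$ for a critical point $c$ with $f(c)\in X$. A \emph{chain} of length $n$ is a rising sequence $x_0,\dots,x_n$ such that each $x_j$ with $j<n$ is regular or singular, $z_n\in Y$, and $h_n\le\delta$. The chain is \emph{regular} if all $x_j$ with $j<n$ are regular.
\end{definition}

Singular points have $z\in Y$. So a segment of a chain that ends at a singular point, or at $x_n$, is again a chain.

\begin{lemma}\label{lem:regular}
There is $\epsilon>0$ such that every regular chain has the following properties, with constants independent of $\delta$.
\begin{enumerate}
\item\label{r1} The map $f^n$ sends $D(z_0,\epsilon h_0)$ univalently into $D(z_n,r_*)$.
\item\label{r2} For $k\le n$ the distortion of $\widehat{f^k}$ at $x_0$ is at most $C$.
\item\label{r3} For each $M$ there is $M'$ such that $f^n(D(z_0,Mh_0))\subset D(z_n,M'h_n)$, provided that $M'\delta\le r_*$.
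\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:G}\,\ref{G1}, $z_j=f^j(z_0)$ and $h_j\ge h_0(f^j)^\#(z_0)>0$. Put $r=h_0(f^n)^\#(z_0)/C_0$, so that $r\le h_n\le r_*/2$. Let $W_j$ be the component of $f^{-(n-j)}(D(z_n,r))$ containing $z_j$. For $j<n$, Lemma~\ref{lem:pullback}\,\ref{p2} gives
\[
\diam W_j\le\frac{C_0r}{(f^{n-j})^\#(z_j)}=h_0(f^j)^\#(z_0)\le h_j<\dist(z_j,S).
\]
So none of these sets contains a critical point, and $f^n\colon W_0\to D(z_n,r)$ is conformal. By Koebe's $1/4$-theorem, $W_0\supset D(z_0,\epsilon h_0)$ with $\epsilon\asymp1/C_0$. This proves \ref{r1}.

The map $f^k$ sends the same disk univalently into $W_k$. Thus $h_0|\nabla\log(f^k)^\#(z_0)|\lesssim1/\epsilon$ by Koebe's distortion theorem, and \ref{r2} follows from \eqref{eq:Dlift}. Finally, $\diam W_0\ge\epsilon h_0$ and $r\le h_n$, so \ref{r3} follows from Lemma~\ref{lem:pullback}\,\ref{p3}.
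\end{proof}

\begin{proposition}\label{prop:chains}
Let $\nu=\#\crit(f)$. If $\delta$ is small enough, the following hold.
\begin{enumerate}
\item\label{ch1} In any chain, $x_j$ is singular for at most $\nu$ indices $j<n$.
\item\label{ch2} For each compact set $Y'\subset X$ and each $\eta>0$, the chains with $z_0\in Y'$ and $h_0\ge\eta$ have bounded length.
\end{enumerate}
\end{proposition}

\begin{proof}
\ref{ch1} Let $x_j$ be singular for the critical point $c'$, of local degree $k$. Corollary~\ref{cor:cone}, applied in charts at $c'$ and $f(c')$, gives
\[
|z_{j+1}-f(c')|\lesssim h_j^k\lesssim h_{j+1}.
\]
Suppose $|w-z_j|<Mh_j$. Then $|w-c'|<(M+1/\kappa)h_j$. If $\delta$ is small in terms of $M$, it follows that $|f(w)-z_{j+1}|<M_1h_{j+1}$, where $M_1$ depends on $M$ but not on $\delta$. Let $j'>j$ be the next singular index. Apply Lemma~\ref{lem:regular}\,\ref{r3} to $x_{j+1},\dots,x_{j'}$. For small $\delta$ we obtain
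\begin{equation}\label{eq:shadow}
|w-z_j|<Mh_j\quad\Longrightarrow\quad|f^{j'-j}(w)-z_{j'}|<M_2h_{j'},
\end{equation}
where $M_2$ again depends on $M$ but not on $\delta$.

Suppose there are $\nu+1$ singular indices. Among the first $\nu+1$ of them, two indices $i<i'$ belong to the same critical point $c$. Start at time $i$ with $w=c$ and $M=2/\kappa$, and apply \eqref{eq:shadow} at most $\nu$ times. For small $\delta$ this gives $|f^{i'-i}(c)-c|\le C\delta$, with $C$ independent of $\delta$ and of the chain. But $\inf_{n\ge1}|f^n(c)-c|>0$ by \ref{a}. This is a contradiction if $\delta$ is small.

\smallskip
\ref{ch2} Consider regular chains first. If their lengths were unbounded, Lemma~\ref{lem:regular}\,\ref{r1} would give a fixed disk $D$ and times $n_i\to\infty$ such that $f^{n_i}(D)$ lies in a disk of radius $r_*$ centered in $Y$. Then $(f^{n_i})$ is normal on $D$. So $D$ contains no repelling periodic point, and it lies in the Fatou set. Hence $f$ is of type II or III and $f^n\to\infty$ on $D$, a contradiction.

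Thus only finitely many $n$ occur. By Lemma~\ref{lem:regular}\,\ref{r1}, the point $z_0$ has distance at least $\epsilon\eta$ from the critical points of $f^n$. So $h_n\ge\eta\,(f^n)^\#(z_0)$ has a positive lower bound. The endpoints of these regular chains therefore lie in a compact subset of $\Hy$. If one more step follows, it leads to a point of $Y''\times[\eta',\infty)$, where the compact set $Y''\subset X$ and $\eta'>0$ depend only on $Y'$ and $\eta$. By \ref{ch1}, at most $\nu+1$ repetitions of this argument exhaust any chain.
\end{proof}

\subsection{The extension}
Fix $\delta$ as in Proposition~\ref{prop:chains}. Let $Q=\B$ for type I, and $Q=\{x\in\Hy:|x|<R\}$ otherwise. Let $Z$ consist of the points of $Q$ that have height greater than $\delta$ or are neither regular nor singular. We define a trap $T$ and a diffeomorphism $H$ with compact support in $\Hy$, such that $H$ moves each point to a point above it and $H(G(Z))\subset T$.

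For type I, the set $Z=\{h>\delta\}$ is a ball about the center, and $G(Z)$ is relatively compact. Let $T\subset Z$ be a small ball about the center on which $G$ is a translation. Let $H$ be a radial map that equals $x\mapsto\theta x$ on a ball containing $G(Z)$, where $\theta$ is so small that $H(G(Z))$ is relatively compact in $T$.

For types II and III, let $T=\{h\ge2R\}$. A point of $Z$ with $h\le\delta$ satisfies $\kappa|z-q|\le h$ for a pole $q$. By Corollary~\ref{cor:cone}, $G$ maps such a point into $T$ if $h$ is small. Hence $G(Z)\setminus T$ is relatively compact in $\Hy$. Let $H$ be the flow, for a sufficiently long time, of a suitable compactly supported vector field $v\,\partial_h$ with $v\ge0$.

In all cases put
\[
F=H\circ G.
\]
This is a quasi-regular extension of $f$, its orbits are rising, and $F(Z)\subset T$.

\begin{proof}[Proof of sufficiency in Theorem~\ref{thm:main}]
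Let $x_0,\dots,x_n$ be an orbit of $F$ along which the chain rule holds. This is the case for almost every $x_0$. Distortion is submultiplicative, so it suffices to cut the orbit into a bounded number of pieces of bounded distortion. Single steps are such pieces.

Excursions are such pieces as well. Indeed, $K_G(x_j)\le1+C|x_j|^{-2}$ by Proposition~\ref{prop:G}\,\ref{G3}, and Lemma~\ref{lem:excursion} bounds the product of these numbers. By the same lemma, only a bounded number of the points $x_j$ lie in the compact set $G^{-1}(\supp H)$.

If the orbit visits $Z$, its next point lies in $T$. For type I, $F$ is a similarity from $T$ into itself, so the rest of the orbit causes no distortion. For types II and III, Lemma~\ref{lem:excursion} shows that all later heights are at least $R$, so the rest of the orbit is an excursion. We may therefore assume that the orbit avoids $Z$. After removing a final excursion and one step, we may also assume that $x_n\in Q\setminus Z$.

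The orbit is now a chain. Its points in $Q$ are regular or singular and have height at most $\delta$. A point outside $Q$ starts an excursion that ends in $Q\setminus Z$, so its height is at most $2\delta<\kappa$. It also has $\dist(z,S)\ge1$, and hence it is regular.

Let $i$ be the first index with $G(x_i)\in\supp H$, and let $i=n$ if there is none. If $i<n$, then $x_{i+1}\in\supp H$. By Proposition~\ref{prop:chains}\,\ref{ch2}, $n-i$ is bounded. Near each of $x_0,\dots,x_{i-1}$ we have $F=G$. By Proposition~\ref{prop:chains}\,\ref{ch1}, the orbit up to time $i$ consists of at most $\nu$ steps from singular points and at most $\nu+1$ initial segments of regular chains. Near the first point of such a segment, of length $k$ say, we have $F^k=\widehat{f^k}$. Its distortion is bounded by Lemma~\ref{lem:regular}\,\ref{r2}.
\end{proof}

\section{Necessity of the conditions}\label{sec:necessity}

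In this section $f$ is a rational map of degree at least two, and $F$ is an extension of $f$ whose iterates are all $K$-quasi-regular. Let $p$ be the point from Theorem~\ref{thm:DW}. We return to the notation of Section~\ref{sec:notation}.

We first prove \ref{b} and identify $p$. Next we bound the time that an orbit can spend away from $p$. This bound allows us to control the degree of pull-backs along a critical orbit, which gives \ref{a}.

\subsection{The Denjoy--Wolff point}

\begin{lemma}\label{lem:fatou}
No critical point of $f$ is periodic. Every orbit in the Fatou set of $f$ converges to $p$. If $p$ is a parabolic fixed point of $f$, it has only one attracting petal. In particular \ref{b} holds.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:cone}, all local degrees of all iterates of $f$ are at most $\beta$. This gives the first claim.

Let $z$ be in the Fatou set, say $z\ne\infty$, and let $0<\epsilon<1$. Choose $r$ such that $\diam_\sigma f^n(D(z,r))\le\epsilon$ for all $n$. By Corollary~\ref{cor:spherical}, $F^n(z,r)$ is within $C\epsilon$ of $f^n(z)$ in $\overline\B$. Since $F^n(z,r)\to p$ and $\epsilon$ is arbitrary, $f^n(z)\to p$.

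Suppose that $p=0$ is parabolic with $m\ge2$ attracting petals. After passing to an iterate we have $f'(0)=1$. Choose disks $D(z_i,r)$, $i=1,2$, compactly contained in two different petals. On these disks $n^{1/m}f^n$ converges uniformly to distinct constants $v_1,v_2$. By Lemma~\ref{lem:compare}\,\ref{c1}, $F^n(z_i,r)$ is at bounded distance from a point $(f^n(z_i),\Delta_{i,n})$ with $\Delta_{i,n}=o(n^{-1/m})$. Since $|f^n(z_1)-f^n(z_2)|\asymp n^{-1/m}$, we get $\rho(F^n(z_1,r),F^n(z_2,r))\to\infty$. This contradicts the Schwarz lemma.

Now \ref{b} follows from the classification of periodic Fatou components.
\end{proof}

\begin{lemma}\label{lem:type}
If $p\in\CDach$, then $p$ is an attracting or parabolic fixed point of $f$.
\end{lemma}

\begin{proof}
Let $p=0$ and $\mu=f'(0)$. Write $x_n=F^n(o)=(z_n,h_n)$, so that $x_n\to0$.

Suppose $|\mu|>1$. For fixed $k$ and all large $n$, Lemma~\ref{lem:compare}\,\ref{c1}, applied to $F^k$ and $D(z_n,h_n)$, gives $h_{n+k}\ge|\mu|^kh_n/C$, with $C$ independent of $k$. For large $k$ this contradicts $h_n\to0$.

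Now suppose that $|\mu|=1$ and that $\mu$ is not a root of unity. We will find a ball whose forward images have bounded overlap but infinite total volume.

\smallskip
\emph{Step 1: $F$ is injective near $0$.} Let $U\subset\R^3$ be a normal neighborhood of $0$ for $F$, so small that $f$ is injective on $U\cap\C$. Since $F^{-1}(\CDach)=\CDach$, each $z\in U\cap\C$ is the only preimage of $F(z)$ in $U$. So $F$ has the same local index at $z$ as at $0$. The branch set has dimension at most $1$ and cannot contain $U\cap\C$. Hence this index is $1$, and $F$ is injective on $U$.

\smallskip
\emph{Step 2: the iterates are injective on a cone.} By the Schwarz lemma, $\rho(x_n,x_{n+1})\le C$. By Lemma~\ref{lem:compare}\,\ref{c1}, $x_{n+1}$ is also at bounded distance from $(f(z_n),h_n)$ for large $n$. Thus $|f(z_n)-z_n|\lesssim h_n$, and so $|z_n|\lesssim h_n$ because $\mu\ne1$.

Put $a_t=(0,t)$. As $h_{n+1}\asymp h_n\to0$, each ball $B(a_t,t/2)$ with $t\le1$ lies at bounded distance from some $x_n$, and $n\to\infty$ as $t\to0$. By the Schwarz lemma there is $t_0>0$ such that all orbits starting in $\bigcup_{t\le t_0}B(a_t,t/2)$ stay in $U$. All iterates of $F$ are injective on this set.

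Let $B_t=B(a_t,t/8)$. Theorem~\ref{thm:qr}\,\ref{qs} gives $\diam F^k(B_{t'})\le C(K)\diam F^k(B_t)$ for $7t/8\le t'\le t\le t_0$. So there is $\gamma=\gamma(K)>0$ with
\begin{equation}\label{eq:holder}
\diam F^k(B_t)\lesssim t^{-\gamma}\diam F^k(B_{t_0})\qquad\text{for }t\le t_0,\ k\ge0.
\end{equation}
By the same theorem, the volume of $F^k(B_{t_0})$ is comparable to the cube of its diameter.

\smallskip
\emph{Step 3: volumes.} Fix an integer $M\ge3(1+\gamma)$. Since $\mu$ is not a root of unity, there is a local coordinate in which $f(w)=\mu w+O(w^{M+1})$. It follows that $|f^k(z)|\le4|z|$ for $|z|\le r_k=c_0k^{-1/M}$, where $0<c_0\le t_0$ is a constant. As $|(f^k)'(0)|=1$, Lemma~\ref{lem:compare}\,\ref{c1} gives $h(F^k(a_t))\asymp t$ for $t\le r_k$.

So for a fixed large $L$ we have $|F^k(a_{r_k})-F^k(a_{r_k/L})|\gtrsim r_k$. The segment between $a_{r_k}$ and $a_{r_k/L}$ is covered by a bounded number of balls $B_t$ with $r_k/L\le t\le r_k$. By \eqref{eq:holder}, $\diam F^k(B_{t_0})\gtrsim r_k^{1+\gamma}$. Hence $F^k(B_{t_0})$ has volume at least $1/(Ck)$, and the sum of these volumes diverges.

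On the other hand, $F^k\to0$ uniformly on $B_{t_0}$. So there is $k_0$ with $F^k(B_{t_0})\cap B_{t_0}=\emptyset$ for $k\ge k_0$. Since $F$ is injective on $U$, also $F^{j+k}(B_{t_0})\cap F^j(B_{t_0})=\emptyset$ for all $j\ge0$ and $k\ge k_0$. Thus the sets $F^k(B_{t_0})\subset U$ have bounded overlap and finite total volume. This is a contradiction.
\end{proof}

If $p\in\CDach$, we conjugate from now on so that $p=\infty$ and
\begin{equation}\label{eq:normal}
f(z)=\lambda z+b+O(1/z),\qquad\text{with }|\lambda|>1\text{ or }\lambda=b=1.
\end{equation}
This is possible by the last two lemmas.

\subsection{The time spent away from $p$}

\begin{lemma}\label{lem:time}
Let $V'$ be a neighborhood of $p$ in $\Hy\cup\CDach$. There is $C$ such that the following holds for all $L\ge2$. If $\rho(x,o)\le L$, then $F^j(x)\notin V'$ for at most $CL^C$ indices $j\ge0$.
\end{lemma}

\begin{proof}
Put $y_0=p$ if $p\in\Hy$, and $y_0=o$ otherwise. Choose points $y_1,\dots,y_\ell=x$ with $\ell\lesssim L$ and $\rho(y_i,y_{i+1})\le1$. By the Schwarz lemma, $\rho(F^j(y_i),F^j(y_{i+1}))\le3\beta$ for all $j$.

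Suppose first that $p\in\Hy$. We may assume that $V'$ is a hyperbolic ball about $p$, of radius $s$ say. If $F^j(x)\notin V'$, then some $F^j(y_i)$ lies in the shell $\{s\le\rho(\cdot,p)\le s+3\beta\}$. The iterates converge to $p$ uniformly on this shell, so each orbit visits it a bounded number of times. Hence there are at most $CL$ such indices $j$.

Now let $p=\infty$. Choose $z$ real and large. By \eqref{eq:normal}, no iterate has a pole in $D(z,1)$, and $|f^k(z)|\gtrsim k$ and $|(f^k)'(z)|\gtrsim1$. Lemma~\ref{lem:compare}\,\ref{c1}, the Schwarz lemma and \eqref{eq:cosh} give a constant $c_0>0$ with
\[
h(F^k(o))\ge c_0,\qquad\rho(F^k(o),o)\ge\log k-C.
\]
If $y$ and $F^k(y)$ both lie within distance $s$ of $o$, then $\log k-C\le\beta(s+2)+s$. So each orbit has at most $Ce^{(\beta+1)s}$ points within distance $s$ of $o$.

Suppose $F^j(x)\notin V'$, so that $|F^j(x)|\le C$. Let $i$ be the largest index with $h(F^j(y_i))\ge c_0$. The points $F^j(y_{i+1}),\dots,F^j(y_\ell)$ have height less than $c_0$. So each step from $F^j(y_i)$ to $F^j(y_\ell)$ has bounded Euclidean length, and $|F^j(y_i)|\lesssim L$. By \eqref{eq:cosh}, $\rho(F^j(y_i),o)\le2\log L+C$. For each $i$ this happens for at most $CL^{2\beta+2}$ indices $j$. The claim follows.
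\end{proof}

\subsection{Recurrent critical points}
Suppose that $c$ is a recurrent critical point. By Lemma~\ref{lem:fatou} it is not periodic and lies in $J(f)$. We may assume $c=0$. Write $\zeta_j=f^j(0)$. These points are different from $p$.

Let $V=\emptyset$ if $p\in\Hy$, and $V=\{|z|>R\}\cup\{\infty\}$ with $R$ large if $p=\infty$. Call a time $j\ge0$ \emph{good} if $\zeta_j\notin V$.

\begin{lemma}\label{lem:passage}
There is $\epsilon_0\in(0,1/2)$ with the following property. If $j<j'$ are consecutive good times, then $f^{j'-j-1}$ has a univalent inverse branch $\varphi$ on $D_\sigma(\zeta_{j'},\epsilon_0)$ with $\varphi(\zeta_{j'})=\zeta_{j+1}$, whose image has spherical diameter at most $1$.
\end{lemma}

\begin{proof}
If $j'=j+1$, take the identity. Otherwise $J(f)$ meets $V$, so $\lambda=b=1$ in \eqref{eq:normal}, and $R-2\le|\zeta_{j'}|\le R$. For a constant $R_0$ independent of $R$, the region $\{\Re z+|\Im z|>R_0\}$ is forward invariant and lies in the Fatou set. Hence $\Re\zeta_{j'}<-R/2$. The local inverse of $f$ at $\infty$ maps the half-plane $\{\Re z<-R/4\}$ into itself, and its iterates take $\zeta_{j'}$ to $\zeta_{j'-1},\dots,\zeta_{j+1}$. They provide $\varphi$.
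\end{proof}

Put $d_j(r)=\diam_\sigma f^j(D(0,r))$. Fix $\epsilon_1\in(0,\epsilon_0/2)$ so small that $\epsilon_1$ times the spherical Lipschitz constant of $f$ is at most $1$. By Corollary~\ref{cor:spherical} we may also assume that there is a neighborhood $V'$ of $p$ such that
\begin{equation}\label{eq:away}
F^j(0,r)\notin V'\qquad\text{whenever $j$ is good and }d_j(r)\le\epsilon_1.
\end{equation}
For a good time $m$, let $r_m$ be the largest $r$ such that $d_j(r)\le\epsilon_1$ for all good $j\le m$.

\begin{proposition}\label{prop:size}
There is $c_1>0$ such that $d_m(r_m/2)\ge c_1$ for all good $m$.
\end{proposition}

\begin{proof}
In this proof $j$ and $j'$ denote good times that are at most $m$. Write $r=r_m$, $x=(0,r)$, $\Delta_j=d_j(r/2)$ and $\eta=\max_j\Delta_j$. By Corollary~\ref{cor:spherical},
\begin{equation}\label{eq:depth}
|\rho(F^j(x),o)-\log(1/\Delta_j)|\le C.
\end{equation}

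\emph{Step 1: $\eta$ is bounded below.} For $L\ge2$, apply Lemma~\ref{lem:time} to $F^j(x)$, where $j$ is the first time with $\Delta_j\ge e^{-L}$. By \eqref{eq:away} and \eqref{eq:depth}, there are at most $CL^C$ times $j$ with $\Delta_j\ge e^{-L}$. Put $\alpha=1/(2\beta)$. For small $\eta$ we obtain
\[
\sum_j\Delta_j^\alpha\lesssim\sum_{L\ge\log(1/\eta)}L^Ce^{-\alpha L},
\]
where $L$ runs over integers. The right side does not depend on $m$ and tends to $0$ with $\eta$.

Assume that $\eta$ is so small that the left side is at most $1/4$. Define $s_0=2r$, and $s_{j'}=(1-\Delta_{j'}^\alpha)s_j$ for consecutive good times $j<j'$. Then $3r/2\le s_j\le2r$. We claim that
\begin{equation}\label{eq:induction}
d_j(s_j)\le\epsilon_1\quad\text{for all }j,
\end{equation}
provided that $\eta$ is less than a constant $\eta_0>0$ independent of $m$. Since \eqref{eq:induction} contradicts the maximality of $r$, this will show $\eta\ge\eta_0$.

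For $j=0$ we have $d_0(2r)\le4\Delta_0\le4\eta$. Suppose that $d_j(s_j)\le\epsilon_1$, and let $j'$ be the next good time. Then $d_{j+1}(s_j)\le1$. The spherical versions of Lemma~\ref{lem:compare}\,\ref{c2} and \ref{c3}, applied to $F^{j+1}$, give
\[
d_{j+1}(s_{j'})\lesssim\Delta_{j'}^{-1/2}\,d_{j+1}(s_j/2)\lesssim\Delta_{j'}^{-1/2}\,d_{j+1}(r/2).
\]
Let $\varphi$ be as in Lemma~\ref{lem:passage}, and let $\xi$ be the spherical norm of its derivative at $\zeta_{j'}$. The set $f^{j'}(D(0,r/2))$ lies in $D_\sigma(\zeta_{j'},\epsilon_0/2)$, and $f^{j+1}=\varphi\circ f^{j'}$ on $D(0,r/2)$. So $d_{j+1}(r/2)\lesssim\xi\Delta_{j'}$ by Koebe's distortion theorem. Therefore
\[
d_{j+1}(s_{j'})\lesssim\xi\,\eta^{1/2}.
\]
By Koebe's $1/4$-theorem, $\varphi(D_\sigma(\zeta_{j'},\epsilon_1/2))$ contains the spherical disk about $\zeta_{j+1}$ of radius $\epsilon_1\xi/C$. If $\eta$ is small, it thus contains $f^{j+1}(D(0,s_{j'}))$. Hence $d_{j'}(s_{j'})\le\epsilon_1$, which proves \eqref{eq:induction}.

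\smallskip
\emph{Step 2: conclusion.} By Step 1 and \eqref{eq:depth}, some $F^j(x)$ with $j\le m$ lies in a compact set $E\subset\Hy$ that does not depend on $m$. Since $F^n\to p$ uniformly on $E$, the set $\bigcup_nF^n(E)\setminus V'$ is relatively compact in $\Hy$. It contains $F^m(x)$ by \eqref{eq:away}. So $\Delta_m$ is bounded below by \eqref{eq:depth}.
\end{proof}

\begin{proof}[Proof of necessity in Theorem~\ref{thm:main}]
Condition \ref{b} is part of Lemma~\ref{lem:fatou}. Suppose that \ref{a} fails, and keep the setting above.

For each $k\ge1$ there are a time $m_k$ and a component $W_k$ of $f^{-m_k}(D(0,1/k))$, containing $0$, on which $f^{m_k}$ has degree at least $2^k$. To see this, start with $W=D(0,1/k)$. By recurrence there is $n\ge1$ with $\zeta_n\in W$. The component of $f^{-n}(W)$ containing the critical point $0$ is mapped onto $W$ with degree at least $2$. Replace $W$ by this component, and carry out this step $k$ times in all.

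We have $\zeta_{m_k}\to0$, so $m_k$ is good for large $k$. The maps
\[
g_k(w)=f^{m_k}(r_{m_k}w),\qquad w\in\D,
\]
have images of spherical diameter at most $\epsilon_1$. A subsequence therefore converges locally uniformly to a holomorphic function $g$ with $g(0)=0$. By Proposition~\ref{prop:size}, $g$ is not constant.

Choose $s\in(0,1)$ such that $g$ has no zero in $\{0<|w|\le s\}$. For large $k$ in the subsequence, $|g_k|>1/k$ on $\{|w|=s\}$, and so $W_k\subset D(0,sr_{m_k})$. Thus $g_k$ has at least $2^k$ zeros in $D(0,s)$, counted with multiplicity. By Hurwitz's theorem their number equals the order of $g$ at $0$ for large $k$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $J(f)=\CDach$, then \ref{b} holds and there is no parabolic cycle. So \ref{a} is equivalent to semi-hyperbolicity. The extension from Section~\ref{sec:uqr} is a contracting similarity on $T$ and has an attracting fixed point there. By Theorem~\ref{thm:DW} this point attracts all of $\B$, and its reflection attracts the exterior of $\B$.

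Finally, a critical point of an expanding rational Thurston map has a finite orbit. It is not periodic, since it lies in the Julia set. Hence it is not recurrent.
\end{proof}

\end{document}
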